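\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\sE}{\mathcal E}
\newcommand{\sH}{\mathcal H}
\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}
\newcommand{\OK}{\overline{K}}
\newcommand{\OQ}{\overline{\Q}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

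\title[Multiplicative independence of multipliers]{Multiplicative independence of multipliers for rational maps on the Riemann sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Ji--Xie--Zhang, the multipliers of a non-exceptional rational map generate a group of infinite rank. We show that if the map is not postcritically finite, then, after finitely many cycles are discarded, the multipliers of any $N$ cycles generate a group of rank at least $N/\kappa$. Here $\kappa$ is the number of grand orbits of wandering critical points, and this constant is optimal. Moreover, the length spectrum of such a map has bounded multiplicity. For every rational map over a number field, we prove that the Lyapunov exponent at each place is the limit of the Galois averages of characteristic exponents along any sequence of distinct cycles. We also prove the form of Ih's conjecture in which the base point is critical and the whole forward orbit is required to be integral.
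\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a complex rational map of degree $d\geq 2$. For a cycle $C$ of $f$, we denote by $|C|$ its period, by $\rho(C)$ its multiplier, and by $\chi(C):=|C|^{-1}\log|\rho(C)|$ its characteristic exponent. The multipliers of the \emph{exceptional} maps (power, Chebyshev and Latt\`es maps) satisfy many multiplicative relations. Rigidity theorems of Zdunik \cite{Zdu90}, Ji--Xie \cite{JX23} and Huguin \cite{Hug23} characterize these maps by the degeneracy of their multipliers. The purpose of this paper is to bound the number of relations for other maps.

Levy and Tucker asked whether the non-zero multipliers of a non-exceptional map generate a group of infinite rank. Ji--Xie--Zhang \cite{JXZ23} gave a positive answer in a stronger form:

\begin{thm}\label{thm:jxz}
If $f$ is not exceptional, then its finite characteristic exponents span an infinite dimensional $\Q$-vector space.
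\end{thm}

See also \cite{ML26} for related rigidity results over finitely generated fields. Theorem \ref{thm:jxz} produces some infinite family of independent multipliers, but it gives no information on a prescribed family of cycles. For instance, it leaves open whether infinitely many cycles can have the same characteristic exponent.

\medskip

We settle this problem, with the optimal bound, for {\bf every map that is not postcritically finite} and {\bf every family of cycles}. A point is \emph{wandering} if its forward orbit is infinite. Let $\kappa(f)\leq 2d-2$ be the number of grand orbits that contain a wandering critical point. Thus $f$ is postcritically finite (PCF) exactly when $\kappa(f)=0$.

\begin{thm}\label{thm:main}
Let $f$ be a complex rational map of degree $d\geq2$ which is not PCF, and set $\kappa:=\kappa(f)$. There is a finite set $\sE$ of cycles, containing the super-attracting ones, such that for any $N\geq1$ and any distinct cycles $C_1,\dots,C_N\notin\sE$,
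$$\rank\,\langle\rho(C_1),\dots,\rho(C_N)\rangle\geq \frac N\kappa
\qquad\text{and}\qquad
\dim_\Q\sum_{i=1}^N\Q\,\chi(C_i)\geq\frac N{2\kappa}.$$
Here $\langle\cdot\rangle$ denotes the subgroup of $\C^*$ generated by the given elements.
\end{thm}

Equality can occur in both bounds, see Example \ref{exa:sharp}. The following statements are special cases.

\begin{cor}\label{cor:main}
Let $f$, $\kappa$ and $\sE$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item A subgroup of $\C^*$ of finite rank contains the multipliers of only finitely many cycles.
\item Outside $\sE$, at most $\kappa$ cycles have the same multiplier, and at most $2\kappa$ cycles have the same length $|\rho(C)|$ or the same characteristic exponent.
\item If $f(z)=z^d+c$, then the multipliers of all the cycles outside $\sE$ are multiplicatively independent.
\end{enumerate}
\end{cor}

By contrast, the length spectrum of a compact hyperbolic surface always has unbounded multiplicity, by a theorem of Randol \cite{Ran80}.

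\medskip

The proof of Theorem \ref{thm:main} is arithmetic. Suppose that $f$ is defined over a number field $K$. For a place $v$ of $K$, let $\mu_v$ be the canonical measure, let $L_v(f)$ be its Lyapunov exponent, and set $\nu_v:=[K_v:\Q_v]/[K:\Q]$. Szpiro--Tucker \cite{ST12} proved that a function with algebraic logarithmic poles can be integrated against $\mu_v$ by averaging it over \emph{all} the points of period $n$ and letting $n\to\infty$. In particular this computes $L_v(f)$. They raised the problem of proving such results for an arbitrary sequence of Galois orbits of preperiodic points. For points that merely have small height this is false, see Autissier \cite{Aut06}. We solve the problem for the Lyapunov exponent and the characteristic exponents of cycles. Here PCF maps are allowed.

\begin{thm}\label{thm:lyap}
Let $f$ be a rational map of degree $d\geq2$ over a number field $K$. Let $(C_k)$ be any sequence of distinct cycles, and set $\rho_k:=\rho(C_k)$. Then for every place $v$ of $K$,
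$$\lim_{k\to\infty}\frac{\log|N_{K(\rho_k)/K}(\rho_k)|_v}{|C_k|\,[K(\rho_k):K]}=L_v(f).$$
Moreover, the absolute logarithmic Weil height $h$ satisfies
$$\lim_{k\to\infty}\frac{h(\rho_k)}{|C_k|}=\sum_v\nu_v\max\{L_v(f),0\}\geq\frac12\log d.$$
\end{thm}

Let $S$ be a finite set of places of $K$ containing the archimedean ones. A point $x\in\P^1(\OK)$ is \emph{$S$-integral relative to} $\alpha\in\P^1(K)$ if no conjugate of $x$ has the same reduction as $\alpha$ at a place outside $S$. Ih conjectured that for wandering $\alpha$, only finitely many preperiodic points are $S$-integral relative to $\alpha$. This is known for exceptional maps such as $z^2$ and Latt\`es maps \cite{BIR08}, and when $\alpha$ lies in the Fatou set at every place \cite{Pet08}. In general, it is known that there are only finitely many $n$ for which all the points of period $n$ are $S$-integral \cite{ST12}. When $\alpha$ is critical, we replace the set of all points of period $n$ by a single orbit, with no condition on the position of $\alpha$.

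\begin{thm}\label{thm:ih}
Let $f$, $K$ and $S$ be as above, and let $c\in\P^1(K)$ be a wandering critical point. Then only finitely many preperiodic points have a forward orbit consisting of points that are $S$-integral relative to $c$. Consequently, only finitely many cycles have a multiplier that is an $S$-unit.
\end{thm}

We do not prove Ih's conjecture itself, which concerns individual points and arbitrary $\alpha$. Our proof also gives no effective bound for the set $\sE$.

\medskip

The main task is to control the logarithmic pole at a critical point $c$ on the union $X$ of the Galois conjugates of a cycle of period $n$. By the recurrence estimate of Przytycki \cite{Prz93} (see also \cite{DPU96}), the pole can be cut off at the scale $e^{-O(n)}$. Cut-offs of this kind were used by Okuyama \cite{Oku15} for Lyapunov exponents and by Hao--Ji \cite{HJ26} for iterated preimages. The new point is that two points of $X$ at distance $e^{-t}$ from $c$ produce, under iteration, on the order of $t$ different close pairs. An energy inequality then shows that all the points of $X$ except the closest one are negligible. The closest point is negligible too once the number of conjugate cycles tends to infinity.

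We prove that this number does tend to infinity in Section \ref{sec:few}, by a Frobenius argument. That section is close to the work of Ferraguti--Pagano \cite{FP26} on small points in $K^{\rm ab}$, see also Ji--Song--Xie \cite{JSX26}. Finally, Theorem \ref{thm:ih} gives for each long cycle a prime at which it is attracting, while each prime can serve at most $\kappa$ cycles. The use of wandering critical points to produce $p$-adically attracting cycles appears in \cite{JXZ23}.

\medskip

The last step is not available for PCF maps, since the primes dividing their non-zero multipliers lie above finitely many rational primes. This leaves the following question.

\begin{que}
Let $f$ be PCF and not exceptional. Is the multiplicity of its length spectrum bounded?
\end{que}

\section{Close pairs of preperiodic points}\label{sec:pairs}

In Sections \ref{sec:pairs} to \ref{sec:ih}, $f$ is a rational map of degree $d\geq2$ over a number field $K$. All our statements may be proved after a finite extension of $K$, because a Galois orbit over $K$ is a finite union of Galois orbits over the larger field. So we assume that the critical points $c_1,\dots,c_{2d-2}$, listed with multiplicity, lie in $\P^1(K)$.

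For each place $v$, let $|\cdot|_v$ extend the standard absolute value of $\Q$, and fix an embedding $\OK\subset\C_v$. We put on $\C_v^2$ the Euclidean norm if $v$ is archimedean and the maximum norm otherwise. The chordal distance is
$$[x,y]_v:=\frac{|\hat x\wedge\hat y|_v}{\|\hat x\|_v\|\hat y\|_v},$$
where $\hat x,\hat y\in\C_v^2$ are lifts of $x,y$. The map $f$ is Lipschitz for this distance. We call $v$ \emph{good} if it is a finite place of good reduction. The letter $A$ denotes positive constants which depend only on the fixed data and may change from line to line.

Let $F$ be a homogeneous lift of $f$ over $K$. Define
$$u_v(x):=\lim_{n\to\infty}\frac{\log\|F^n(\hat x)\|_v}{d^n}-\log\|\hat x\|_v-\frac{\log|\Res F|_v}{2d(d-1)},$$
$$g_v(x,y):=-\log[x,y]_v+u_v(x)+u_v(y).$$
We call a set $X\subset\P^1(\OK)$ \emph{admissible} if it is finite, non-empty, invariant under $\Gal(\OK/K)$, and consists of preperiodic points. For $\alpha\in\P^1(K)\setminus X$ we write $g_v(X,\alpha):=|X|^{-1}\sum_{x\in X}g_v(x,\alpha)$. Let $\hat h$ be the canonical height, which is positive exactly at the wandering points. We use the following known facts, where (G1) and (G2) can be found in \cite{BR10,FRL06}.

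\begin{itemize}
\item[(G1)] The function $u_v$ is H\"older continuous and extends continuously to the Berkovich line. We have $\int g_v(x,y)\,d\mu_v(x)=0$ for all $y$. If $v$ is good, then $u_v=0$ and $\mu_v$ is the Dirac mass at the Gauss point.
\item[(G2)] For admissible $X$ and $\alpha\in\P^1(K)\setminus X$, the product formula gives
$$\sum_v\nu_v\sum_{x\neq y\in X}g_v(x,y)=0,\qquad\sum_v\nu_v\,g_v(X,\alpha)=\hat h(\alpha).$$
\item[(G3)] (Equidistribution \cite{BR06,CL06,FRL06}.) If $X_k$ are admissible and $|X_k|\to\infty$, then the uniform probability measures on $X_k$ converge weakly to $\mu_v$ on the Berkovich line.
\item[(G4)] (Baker \cite{Bak06}.) For $N\geq2$ distinct points $z_i\in\P^1(\C_v)$ we have $\sum_{i\neq j}g_v(z_i,z_j)\geq-AN\log N$. An extension of $K$ over which $N\geq 2$ preperiodic points are defined has degree at least $N/(A\log N)$.
\end{itemize}

The spherical derivative of $f$ is
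$$f_v^\#(x)=\frac{|\det DF(\hat x)|_v\,\|\hat x\|_v^2}{|d|_v\,\|F(\hat x)\|_v^2}.$$
Its product along a cycle $C$ is $|\rho(C)|_v$, and $L_v(f)=\int\log f_v^\#\,d\mu_v$. Factoring $\det DF$ gives
\begin{equation}\label{eqn:derivative}
\log f_v^\#(x)=\sum_{i=1}^{2d-2}\log[x,c_i]_v+\psi_v(x),
\end{equation}
where $\psi_v$ is continuous on the Berkovich line and is zero for all but finitely many $v$.

\medskip

The next lemma is a form of the regularization argument of Favre--Rivera-Letelier \cite{FRL06}.

\begin{lem}\label{lem:energy}
For each place $v$ there are $A,\beta>0$ such that for every admissible set $X$ of cardinality $N\geq2$ and every $0<\ep\leq1/4$,
$$\sum_{x\neq y\in X}\log^+\frac{\ep}{[x,y]_v}\leq A\left(N\log N+N^2\ep^\beta\right).$$
\end{lem}

\begin{proof}
At good places the Green function is non-negative, and at the finitely many other places we have (G4). So (G2) implies
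\begin{equation}\label{eqn:upper}
\sum_{x\neq y\in X}g_v(x,y)\leq AN\log N.
\end{equation}

We now drop the index $v$. By continuity we may assume $2\ep\in|\C_v^*|$. For $x\in X$, choose a lift $\hat x$ of norm one and a vector $\hat x^*$ of norm one with $|\hat x\wedge\hat x^*|=1$. Writing $\hat y$ in this basis, we see that $|\hat x\wedge\hat y|+|\hat x^*\wedge\hat y|\geq1$. Hence
\begin{equation}\label{eqn:max}
\max\{|\hat x\wedge\hat y|,\,2\ep|\hat x^*\wedge\hat y|\}\geq\max\{[x,y],\ep\}.
\end{equation}
We claim that there are $\xi_x\in\C_v$ with $|\xi_x|\leq 2\ep$ such that
\begin{equation}\label{eqn:perturb}
\prod_{x\neq y}\left|(\hat x+\xi_x\hat x^*)\wedge(\hat y+\xi_y\hat y^*)\right|\geq\prod_{x\neq y}\max\{[x,y],\ep\}.
\end{equation}
If $v$ is archimedean, average the logarithm of each factor over the torus $|\xi_x|=2\ep$, $x\in X$. By the sub-mean inequality in $\xi_y$ and Jensen's formula in $\xi_x$, this average is at least the logarithm of the left side of \eqref{eqn:max}. If $v$ is finite, the Gauss norm of each factor on the polydisk of radius $2\ep$ is at least the left side of \eqref{eqn:max}. This norm is multiplicative and is attained at some point. The claim follows in both cases.

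Let $x'\in\P^1(\C_v)$ be the class of $\hat x+\xi_x\hat x^*$. These points are distinct by \eqref{eqn:perturb}. Moreover $[x,x']\leq4\ep$ and $\|\hat x+\xi_x\hat x^*\|\leq1+2\ep$. If $\beta\leq1$ is a H\"older exponent of $u$, we get
$$\sum_{x\neq y}g(x',y')\leq\sum_{x\neq y}g(x,y)-\sum_{x\neq y}\log^+\frac\ep{[x,y]}+AN^2\ep^\beta.$$
The left side is at least $-AN\log N$ by (G4), and we conclude with \eqref{eqn:upper}.
\end{proof}

Given $v$ and $\alpha\in\P^1(K)$, define the counting function
$$m_X(t):=\#\{x\in X:[x,\alpha]_v\leq e^{-t}\}.$$

\begin{lem}\label{lem:criterion}
Let $X_k$ be admissible sets with $\alpha\notin X_k$ and $|X_k|\to\infty$. Then $\liminf_k g_v(X_k,\alpha)\geq0$. If moreover
\begin{equation}\label{eqn:tail}
\lim_{T\to\infty}\limsup_{k\to\infty}\frac1{|X_k|}\int_T^\infty m_{X_k}(t)\,dt=0,
\end{equation}
then $g_v(X_k,\alpha)\to0$.
\end{lem}

\begin{proof}
Set $g^T(x):=-\log\max\{[x,\alpha]_v,e^{-T}\}+u_v(x)+u_v(\alpha)$. Then
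$$\sum_{x\in X_k}g_v(x,\alpha)=\sum_{x\in X_k}g^T(x)+\int_T^\infty m_{X_k}(t)\,dt.$$
The function $g^T$ is continuous on the Berkovich line, so by (G3) its averages over $X_k$ tend to $\int g^Td\mu_v$. By (G1) and monotone convergence, this integral tends to $0$ as $T\to\infty$.
\end{proof}

\section{Cycles with few Galois conjugates}\label{sec:few}

For a cycle $C$, let $e(C)$ be the number of its conjugates under $\Gal(\OK/K)$, and let $X(C)$ be their union. This is an admissible set of cardinality $e(C)|C|$. A point is \emph{postcritical} if it has the form $f^j(c_i)$ with $j\geq1$.

\begin{prop}\label{prop:few}
Assume that $f$ has at least five postcritical points. Then for every $E\geq1$, only finitely many cycles satisfy $e(C)\leq E$.
\end{prop}

The points of such a cycle generate an abelian extension of a field of degree at most $E$ over $K$. This field varies with the cycle, so we cannot quote \cite{FP26}, but we follow the same pattern. The distinction between the ramified and unramified cases goes back to Amoroso--Dvornicich \cite{AD00}. The passage from a lift of Frobenius to an invariant form is an idea of Buium \cite{Bui05}.

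Fix an integer $E\geq 1$ and a good place $v$, of residue characteristic $p>d$, at which five postcritical points have distinct reductions. The reduction $\tilde f$ is tamely ramified and has at least five postcritical points. Let $q_v$ be the cardinality of the residue field of $K_v$, and set $q:=q_v^{E!}$. In this section we drop the index $v$ from distances and absolute values.

\begin{lem}\label{lem:frobenius}
There is $0<\theta<1$ such that for each cycle $C$ with $e(C)\leq E$, one of the following holds for some $m=m(C)\geq0$:
\begin{itemize}
\item[(a)] $[f^m(x),x^q]\leq\theta$ for all $x\in C$;
\item[(b)] $0<[f^m(x),x]\leq\theta$ for all $x\in C$.
\end{itemize}
\end{lem}

\begin{proof}
Let $M$ be the fixed field of the stabilizer of $C$ in $\Gal(\overline{K_v}/K_v)$. Then $[M:K_v]\leq E$, so $q$ is a power of the cardinality $q_M$ of the residue field of $M$. Let $\varpi$ be a uniformizer of $M$. The group $G:=\Gal(M(C)/M)$ acts faithfully on $C$ and commutes with $f$. Hence it acts by iterates of $f$, and it is cyclic.

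If $M(C)/M$ is unramified, some power $\sigma$ of the Frobenius satisfies $|\sigma z-z^q|\leq|\varpi|$ for all integral $z\in M(C)$.

Suppose now that the ramification index is $r>1$. Let $G_b$ be the last non-trivial ramification group in the lower numbering, and pick $\sigma\in G_b\setminus\{1\}$. Then $|\sigma z-z|\leq|\varpi|^{(b+1)/r}$ for all integral $z\in M(C)$. We check that $(b+1)/r\geq1/q$, using \cite[Chapter IV]{Ser79}. If $b=0$, the extension is tame and abelian, so $r$ divides $q_M-1$. If $b\geq1$, then $G_b$ is cyclic and killed by $p$, so it has order $p$. Let $b'<b$ be the preceding non-negative jump of the filtration, or $0$ if there is none. By the Hasse--Arf theorem, $(b-b')p/r$ is a positive integer. Thus $b/r\geq1/p\geq1/q$.

In both cases $\sigma$ acts on $C$ as an iterate $f^m$, without fixed points in the ramified case. We apply the above inequalities to $z=x$ or $z=1/x$. The lemma follows with $\theta:=|\varpi_v|^{1/(Eq)}$, where $\varpi_v$ is a uniformizer of $K_v$.
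\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
Suppose that infinitely many cycles satisfy $e(C)\leq E$. We keep an infinite family of them that fall in the same case of Lemma \ref{lem:frobenius}. Set $\phi(x):=x^q$ in case (a) and $\phi(x):=x$ in case (b). Note that $\phi$ commutes with $\tilde f$.

\medskip

{\bf Step 1: an invariant curve.} Let $\Sigma\subset\P^1\times\P^1$ be the set of pairs $(x,f^{m(C)}(x))$, where $C$ runs over the family and $x\in C$. It is an infinite set of periodic points of $f\times f$, and it is invariant under $f\times f$. The stabilizer of $C$ in $\Gal(\OK/K)$ has index at most $E$ and permutes the pairs coming from $C$. So in the Galois orbit of each point of $\Sigma$, a proportion at least $1/E$ of the points $(x,y)$ satisfy $[y,\phi(x)]\leq\theta$.

If $\Sigma$ were Zariski dense, it would contain a generic sequence. By Yuan's theorem \cite{Yua08}, the Galois orbits of a generic sequence of preperiodic points of $f\times f$ equidistribute at $v$ to the canonical measure. Since $v$ is good, this measure is the Dirac mass at the Gauss point of $\P^1\times\P^1$. The function $[y,\phi(x)]$ extends continuously to the Berkovich space and equals $1$ at the Gauss point. This is a contradiction.

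Hence the Zariski closure of $\Sigma$ has dimension one. Let $Z$ be the union of its one-dimensional components. Then $(f\times f)(Z)\subset Z$, and $Z$ contains all but finitely many points of $\Sigma$. In case (b), the diagonal is not a component of $Z$, because it does not meet $\Sigma$.

Let $P$ be a square-free bihomogeneous equation of $Z$ of Gauss norm one. Write $\|P\|(x,y):=|P(\hat x,\hat y)|$ for lifts of norm one. This function is $1$-Lipschitz in $y$. So for all but finitely many $C$ in the family, $\|P\|(x,\phi(x))\leq\theta$ for every $x\in C$. Since $C$ makes up a proportion at least $1/E$ of $X(C)$, (G3) shows that the same inequality holds at the Gauss point. Writing $P$ in affine coordinates, we obtain
\begin{equation}\label{eqn:graph}
\tilde P(t,\phi(t))=0\quad\text{in }\overline{\F}_p[t].
\end{equation}

\medskip

{\bf Step 2: an invariant form.} Let $\sH$ be the completion of $\C_v(t)$ for the Gauss norm. Its residue field is $\overline\F_p(t)$ and its value group is $|\C_v^*|$. For $s\in\{t,f(t)\}$, define
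$$Y(s):=\{y\in\overline{\sH}:P(s,y)=0,\ |y-\phi(s)|<1\}.$$
By \eqref{eqn:graph} and the Newton polygon, $Y(t)$ is not empty. It is stable under $\Gal(\overline\sH/\sH)$ and consists of simple roots.

There are two bijections from $Y(t)$ to $Y(f(t))$. First, by good reduction, the substitution $t\mapsto f(t)$ defines an isometric endomorphism $\iota$ of $\sH$. Any extension of $\iota$ to $\overline\sH$ is isometric, and maps $Y(t)$ bijectively onto $Y(f(t))$. Second, $y\mapsto f(y)$ maps $Y(t)$ into $Y(f(t))$, because $Z$ is invariant and $\phi$ commutes with $\tilde f$. For distinct $y,y'$ in the residue class of $\phi(t)$, the quotient $(f(y)-f(y'))/(y-y')$ has residue $\tilde f'(\phi(t))\neq0$. So this map is injective, hence bijective.

In case (a), set $w(s,y):=-\partial_1P(s,y)/\partial_2P(s,y)$. For $y\in Y(t)$ we have $w(t,y)=dy/dt$. This is not zero, since $y$ has residue $t^q$ and is therefore not constant. By the chain rule,
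$$\frac{w(f(t),f(y))}{w(t,y)}=\frac{f'(y)}{f'(t)},$$
which has residue $\tilde f'(t)^{q-1}$. In case (b), set $w(s,y):=y-s$. For $y\in Y(t)$ we have $w(t,y)\neq0$, since $Z$ does not contain the diagonal. In this case the quotient $w(f(t),f(y))/w(t,y)$ has residue $\tilde f'(t)$.

Let $U:=\prod_{y\in Y(t)}w(t,y)$, which lies in $\sH^*$. Comparing the two bijections, we get
$$\iota(U)=\prod_{y\in Y(t)}w(f(t),f(y)).$$
So $\iota(U)/U$ has residue $\tilde f'(t)^\ell$ for some $\ell\geq1$. Multiply $U$ by a constant so that $|U|=1$, and let $R\in\overline\F_p(t)^*$ be its residue. Then $R\circ\tilde f=(\tilde f')^\ell R$. In other words, $\eta:=(dt)^\ell/R$ satisfies $\tilde f^*\eta=\eta$.

\medskip

{\bf Step 3: counting postcritical points.} For $z\in\P^1(\overline\F_p)$, set $\tau(z):=\ell+\ord_z\eta$. We have $\tau=\ell$ outside a finite set. Since $\tilde f$ is tame and $\eta$ has degree $-2\ell$,
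$$\tau(z)=\deg_z(\tilde f)\,\tau(\tilde f(z)),\qquad\sum_z(\ell-\tau(z))=2\ell.$$
If the backward orbit of $z$ is infinite, it contains a point where $\tau=\ell$, so $\tau(z)=\ell/k$ for an integer $k\geq1$. If it is finite, then $z$ is periodic and totally ramified, so $\tau(z)=0$. Thus $0\leq\tau\leq\ell$ everywhere, and consequently $\tau\leq\ell/2$ at every postcritical point. So $\tilde f$ has at most four postcritical points, contrary to the choice of $v$.
\end{proof}

\section{Periodic points near a critical point}\label{sec:critical}

Fix a place $v$ and a wandering critical point $c$. Let $\Lambda\geq2$ be a Lipschitz constant of $f$ on $\P^1(\C_v)$, and set $\gamma:=1/(2\log\Lambda)$. We write $B(r)$ for the closed ball of center $c$ and radius $r$. The following lemma is essentially \cite[Lemma 1]{Prz93}, and its proof works at every place.

\begin{lem}\label{lem:return}
There is $T_0$ such that if $t\geq T_0$, $j\geq1$, and both $x$ and $f^j(x)$ lie in $B(e^{-t})$, then $j\geq\gamma t$.
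\end{lem}

\begin{proof}
Set $r:=e^{-t}$ and suppose that $j<\gamma t$. Since $c$ is critical, $f$ is $Ar$-Lipschitz on $B(2r)$ for small $r$. So $f^j$ has Lipschitz constant at most $A\Lambda^jr\leq Ae^{-t/2}\leq1/4$ on $B(2r)$ when $t$ is large. As $x$ and $f^j(x)$ lie in $B(r)$, the map $f^j$ is a contraction of $B(2r)$ into itself. Therefore the orbit of $c$ converges to a cycle that meets $B(2r)$. There is at most one cycle to which this orbit converges, and it does not contain $c$. So this is impossible for small $r$.
\end{proof}

We take $\alpha=c$ in the definition of $m_X$, and we enlarge $T_0$ so that $T_0\geq8$.

\begin{lem}\label{lem:count}
Let $X=X(C)$ for a cycle $C$, with $N:=|X|\geq2$. For $t\geq T_0$,
$$m_X(t)\leq1+\frac{A\sqrt{N\log N}}{t}+ANe^{-\beta t/8},$$
where $A$ does not depend on $C$. Moreover $m_X(t)=0$ if $t\geq T_0$ and $t>|C|/\gamma$.
\end{lem}

\begin{proof}
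The second assertion is Lemma \ref{lem:return} with $j=|C|$. For the first, set $m:=m_X(t)$ and consider the ordered pairs
$$(f^j(x),f^j(y)),\qquad x\neq y\in X\cap B(e^{-t}),\quad0\leq j<\gamma t.$$
Since $f$ permutes $X$, each of them consists of two distinct points of $X$. Different triples $(x,y,j)$ give different pairs. Indeed, this is clear when the times are equal. If $f^j(x)=f^{j'}(x')$ with $j<j'$, then $x=f^{j'-j}(x')$, which contradicts Lemma \ref{lem:return}.

We thus have at least $m(m-1)\gamma t$ pairs, and the two points of each pair are at distance at most $2\Lambda^je^{-t}\leq2e^{-t/2}$. Apply Lemma \ref{lem:energy} with $\ep=e^{-t/4}$. Each pair contributes at least $t/4-\log2\geq t/8$, so
$$m(m-1)\,\frac{\gamma t^2}8\leq A\left(N\log N+N^2e^{-\beta t/4}\right).$$
The lemma follows by taking square roots.
\end{proof}

\begin{prop}\label{prop:log}
For every critical point $c$, wandering or not, and every place $v$, we have $g_v(X(C),c)\to0$ as $|C|\to\infty$.
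\end{prop}

\begin{proof}
Note that $c\notin X(C)$ when $|C|$ is large. Suppose first that $c$ is wandering, and write $X=X(C)$, $n=|C|$, $N=e(C)n$. By Lemma \ref{lem:count}, for $T\geq T_0$ and large $n$,
$$\frac1N\int_T^\infty m_X(t)\,dt\leq\frac1{\gamma\,e(C)}+A\sqrt{\frac{\log N}N}\,\log\frac n\gamma+Ae^{-\beta T/8}.$$
The map $f$ has infinitely many postcritical points, so $e(C)\to\infty$ by Proposition \ref{prop:few}. The second term tends to $0$ because $n\leq N$. Hence \eqref{eqn:tail} holds, and Lemma \ref{lem:criterion} applies.

Suppose now that $c$ is preperiodic. Then $\sum_v\nu_vg_v(X(C),c)=0$ by (G2). The terms at good places are non-negative. Each of the finitely many other terms has non-negative lower limit by Lemma \ref{lem:criterion}. So every term tends to $0$.
\end{proof}

\section{Proof of Theorem \ref{thm:lyap}}

There are finitely many cycles of each period, so $|C_k|\to\infty$. In particular $\rho_k\neq0$ for large $k$. Set $X_k:=X(C_k)$. The multipliers of the conjugates of $C_k$ run through the conjugates of $\rho_k$, each the same number of times. Hence
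$$\frac{\log|N_{K(\rho_k)/K}(\rho_k)|_v}{|C_k|\,[K(\rho_k):K]}=\frac1{|X_k|}\sum_{x\in X_k}\log f_v^\#(x).$$
By \eqref{eqn:derivative}, the function $\log f_v^\#+\sum_ig_v(\cdot,c_i)$ is continuous on the Berkovich line. By (G1), its integral against $\mu_v$ is $L_v(f)$. The first assertion now follows from (G3) and Proposition \ref{prop:log}.

For the second assertion, let $a_v(k)$ be the average of $|C_k|^{-1}\log^+|\rho(C')|_v$ over the conjugates $C'$ of $C_k$. Then $h(\rho_k)/|C_k|=\sum_v\nu_va_v(k)$. At a good place we have $f_v^\#\leq1$, so $a_v(k)=0$ and $L_v(f)\leq0$. It remains to show that $a_v(k)\to\max\{L_v(f),0\}$ at each of the finitely many other places.

The lower bound follows from the first assertion. For the upper bound, fix $j\geq1$. Since $\prod_{x\in C'}(f^j)_v^\#(x)=|\rho(C')|_v^j$, we have
$$a_v(k)\leq\frac1{j|X_k|}\sum_{x\in X_k}\log^+(f^j)^\#_v(x).$$
By (G3), the right side tends to $j^{-1}\int\log^+(f^j)_v^\#\,d\mu_v$ as $k\to\infty$. The measure $\mu_v$ is ergodic (see \cite{FRL10} for finite $v$), and $\log f_v^\#$ is $\mu_v$-integrable. By the $L^1$ ergodic theorem, the last quantity tends to $\max\{L_v(f),0\}$ as $j\to\infty$.

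Finally, $L_v(f)\geq\frac12\log d$ at the archimedean places by Ruelle's inequality, and their weights $\nu_v$ add up to $1$. \qed

\section{Proof of Theorem \ref{thm:ih}}\label{sec:ih}

Enlarging $S$ only strengthens the statement. So we assume that every $v\notin S$ is good and satisfies $\psi_v=0$. If $X$ is an admissible set of points that are $S$-integral relative to $c$, then (G1) and (G2) give
\begin{equation}\label{eqn:integral}
\sum_{v\in S}\nu_v\,g_v(X,c)=\hat h(c)>0.
\end{equation}

By Proposition \ref{prop:log}, \eqref{eqn:integral} fails for $X=X(C)$ when $|C|$ is large. So only finitely many cycles consist of $S$-integral points. For any other cycle $C$, there are $v\notin S$ and a point $x$ of a conjugate cycle $C'$ with $[x,c]_v<1$. Then $|\rho(C')|_v<1$ by \eqref{eqn:derivative}, so $\rho(C)$ is not an $S$-unit. This proves the assertion on multipliers.

\medskip

Suppose now that infinitely many preperiodic points have an $S$-integral forward orbit. They form a forward invariant set with finitely many periodic points. By K\"onig's lemma, this set contains a sequence $(x_j)_{j\geq0}$ such that $f(x_{j+1})=x_j$ and $x_j$ has preperiod exactly $j$. Let $X_0$ be the union of the conjugates of the cycle of $x_0$. For $j\geq1$, let $X_j$ be the Galois orbit of $x_j$. These sets are disjoint. The field $K(x_j)$ contains $x_1,\dots,x_j$, so $|X_j|\geq j/(A\log j)$ for $j\geq2$ by (G4).

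Fix $v\in S$. Let $\Lambda\geq2$ be a Lipschitz constant of $f$ at $v$, and let $\delta>0$ be the distance between $X_0$ and $X_1$. If $1\leq j<j'\leq2J$, then $f^{j'-1}$ maps $X_j$ into $X_0$ and $X_{j'}$ into $X_1$. So the distance between $X_j$ and $X_{j'}$ is at least $\delta\Lambda^{-2J}$. Hence at most one of $X_1,\dots,X_{2J}$ meets the ball of center $c$ and radius $\delta\Lambda^{-2J}/3$.

Let $W_J$ be the union of the sets $X_j$ with $J\leq j\leq2J$, omitting this possible exception for each $v\in S$. For large $J$ we have $N:=|W_J|\geq J^{3/2}$. At each $v\in S$ we also have $m_{W_J}(t)=0$ for $t>AJ$. For $t\geq4$, apply Lemma \ref{lem:energy} with $\ep=e^{-t/2}$. Every pair of distinct points at distance at most $e^{-t}$ from $c$ contributes at least $t/4$. Therefore
$$m_{W_J}(t)\leq1+A\sqrt{\frac{N\log N}t}+ANe^{-\beta t/4},$$
and for $T\geq4$,
$$\frac1N\int_T^\infty m_{W_J}(t)\,dt\leq\frac{AJ}N+A\sqrt{\frac{J\log N}N}+Ae^{-\beta T/4}.$$
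The first two terms tend to $0$ as $J\to\infty$. By Lemma \ref{lem:criterion}, $g_v(W_J,c)\to0$ for every $v\in S$. This contradicts \eqref{eqn:integral}. \qed

\section{Proof of Theorem \ref{thm:main}}

We call a cycle \emph{postcritical} if it contains a postcritical point. A rational map has finitely many such cycles, and they include the super-attracting ones. The first lemma is a standard $p$-adic form of Fatou's bound, compare \cite{BIJL14}.

\begin{lem}\label{lem:fatou}
Let $g$ be a rational map of degree $d\geq2$ over a number field $K$. For every place $w$ of $\OK$ that is not above a certain finite set of places of $K$, all the multipliers of $g$ satisfy $|\rho(C)|_w\leq1$, and at most $\kappa(g)$ cycles that are not postcritical satisfy $|\rho(C)|_w<1$.
\end{lem}

\begin{proof}
We exclude the places that are not good, and those where the function $\psi$ in \eqref{eqn:derivative} is not zero. Then $|\rho(C)|_w=\prod_{x\in C}\prod_i[x,c_i]_w\leq1$. If the inequality is strict, some critical point $c$ lies in the residue disk of a point $x\in C$. Identify this disk with the open unit disk, with $x=0$. Then $g^{|C|}(z)=\rho(C)z+a_2z^2+\cdots$ with $|a_i|_w\leq1$, so the orbit of $c$ converges to $C$. If $C$ is not postcritical, then $c$ is wandering. Points in the same grand orbit cannot converge to different cycles, which gives the bound.
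\end{proof}

Now let $f$ be a complex rational map that is not PCF, and let $\bar f$ be the map with complex conjugate coefficients. For a cycle $C$ of $f$, the cycle $\bar C$ of $\bar f$ has multiplier $\overline{\rho(C)}$.

\begin{lem}\label{lem:specialization}
There are a valuation ring $\sO$ of $\C$ and a surjective homomorphism $\pi:\sO\to\OQ$ with the following properties.
\begin{enumerate}
\item The maps $f$ and $\bar f$ reduce under $\pi$ to maps $g$ and $g^*$ of degree $d$, with $1\leq\kappa(g)\leq\kappa(f)$ and $\kappa(g^*)\leq\kappa(f)$.
\item Outside a finite set of cycles of $f$, the map $C\mapsto\pi(C)$ is injective and $\rho(\pi(C))=\pi(\rho(C))$. The same holds for $\bar f$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c$ be a wandering critical point of $f$ and let $F$ be a lift of $f$. Let $R\subset\C$ be the $\OQ$-algebra generated by the coefficients of $F$ and $\bar F$, the inverses of their resultants, the coordinates of a lift $\hat c$, and the inverses of $F^i(\hat c)\wedge F^j(\hat c)$ for $1\leq i<j\leq5$. For every $\OQ$-point $s$ of $\Spec R$, the specialization $f_s$ has degree $d$ and at least five postcritical points. In particular it is not a Latt\`es map.

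Consider the induced morphism from $\Spec R$ to the moduli space $\sM_d$. If it is constant, then every $f_s$ is conjugate to $f$, hence is not PCF. Otherwise its image contains $\OQ$-points of arbitrarily large height. The PCF maps that are not flexible Latt\`es maps form a set of bounded height in $\sM_d(\OQ)$, by \cite[Theorem 1.1]{BIJL14}. So in both cases we can choose $s:R\to\OQ$ such that $g:=f_s$ is not PCF. By Chevalley's extension theorem, $s$ extends to a homomorphism $\pi:\sO\to\OQ$, where $\sO\supset R$ is a valuation ring of $\C$ and $\ker\pi$ is its maximal ideal.

Reduction commutes with the dynamics, and each critical point of $g$ is the reduction of a critical point of $f$. So $\kappa(g)\leq\kappa(f)$. In the same way $\kappa(g^*)\leq\kappa(\bar f)=\kappa(f)$.

Let $y$ be a fixed point of $g^n$. Its multiplicity equals the number of fixed points of $f^n$ that reduce to $y$, counted with multiplicity. If the multiplier of $y$ is not a root of unity, this number is $1$ for all such $n$. Then exactly one periodic point of $f$ reduces to $y$. It has the same period as $y$, and its multiplier reduces to that of $y$. By Fatou's theorem, only finitely many $y$ have a multiplier that is a root of unity. For each of them the multiplicity is bounded independently of $n$, since the characteristic is zero. So only finitely many periodic points of $f$ reduce to them. This proves (2) for $f$, and the proof for $\bar f$ is the same.
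\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $g$, $g^*$ and $\pi$ be given by Lemma \ref{lem:specialization}. Choose a number field $K$ over which $g$, $g^*$ and their critical points are defined. Choose $S$ so that Lemma \ref{lem:fatou} holds for both maps at all the places $w$ not above $S$. Let $\sE$ be the set of cycles $C$ of $f$ with one of the following properties:
\begin{itemize}
\item $C$ or $\bar C$ is excluded in Lemma \ref{lem:specialization} (2);
\item $\pi(C)$ is postcritical for $g$, or $\pi(\bar C)$ is postcritical for $g^*$;
\item the multiplier of $\pi(C)$ is an $S$-unit.
\end{itemize}
This set is finite, by Lemma \ref{lem:specialization} and Theorem \ref{thm:ih} applied to $g$. It contains the super-attracting cycles of $f$.

Let $C_1,\dots,C_N$ be distinct cycles outside $\sE$, and set $\rho_i:=\rho(C_i)$. The reductions of $\rho_i$ and $\bar\rho_i$ are not zero, so these numbers lie in $\sO^*$. For each place $w$ of $\OQ$ not above $S$, consider the homomorphism
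$$\lambda_w:\sO^*\to\R,\qquad\lambda_w(a):=-\log|\pi(a)|_w.$$
By Lemma \ref{lem:fatou}, each of the vectors $(\lambda_w(\rho_i))_i$ and $(\lambda_w(\bar\rho_i))_i$ in $\R^N$ has non-negative entries, at most $\kappa$ of which are not zero. By the last condition defining $\sE$, for each $i$ there is $w$ with $\lambda_w(\rho_i)>0$.

Let $V\subset\R^N$ be the span of the vectors $(\lambda_w(\rho_i))_i$, and extract a basis of $V$ from them. No coordinate vanishes identically on $V$, so the supports of the basis vectors cover $\{1,\dots,N\}$. Thus $\dim V\geq N/\kappa$. The exponent vector of any multiplicative relation among the $\rho_i$ is orthogonal to $V$. Hence
$$\rank\,\langle\rho_1,\dots,\rho_N\rangle\geq\dim V\geq N/\kappa.$$

We apply the same argument to the numbers $|\rho_i|^2=\rho_i\bar\rho_i$. The vectors $(\lambda_w(\rho_i)+\lambda_w(\bar\rho_i))_i$ have at most $2\kappa$ non-zero entries, and their supports still cover $\{1,\dots,N\}$. So the numbers $|\rho_i|^2$ generate a group of rank at least $N/(2\kappa)$. This rank is the dimension of the $\Q$-span of $\chi(C_1),\dots,\chi(C_N)$.
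\end{proof}

\begin{exa}\label{exa:sharp}
Let $f(z)=z/2+z^{k+1}$ with $k\geq1$. It has an attracting fixed point that is not super-attracting, and it has $k$ finite critical points, so $1\leq\kappa(f)\leq k$. The rotations $z\mapsto\zeta z$ with $\zeta^k=1$ commute with $f$. Let $C$ be a cycle of prime period $n>k$. A rotation that preserves $C$ acts on it as an iterate of $f$, of order dividing both $k$ and $n$, so it is the identity. Thus these cycles come in groups of $k$ with the same multiplier. It follows that $\kappa(f)=k$, and that the first bound of Theorem \ref{thm:main} is attained for arbitrarily large $N$.

The map $f(z)=z^2+1$ has $\kappa(f)=1$ and no finite real periodic point. The same reasoning shows that $C\neq\bar C$ for every cycle of odd period $n\geq3$. Since $\chi(C)=\chi(\bar C)$, the second bound is attained as well.
\end{exa}

\end{document}
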